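# A Cantorval criterion for almost every multigeometric series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pratsiovytyi, Vynnyshyn and Vynnyshyn gave a graph criterion for the set of subsums of a multigeometric series to be a Cantorval, for integer coefficients and ratio 1/s. We prove an explicit criterion for arbitrary positive real coefficients and all ratios outside a closed null set. The main step shows that homogeneous self-similar sets on the line typically contain an interval as soon as their similarity dimension exceeds 1. This threshold is sharp, and the previous general one was 2. We also prove that Bernoulli convolutions have a Hölder continuous density for almost every parameter in (1/2,1).

## 1. Introduction

For $k=(k_1,\dots,k_m)\in(0,\infty)^m$ and $q\in(0,1)$, let $E(k;q)$ be the set of subsums of the series with terms $k_iq^n$, where $1\le i\le m$ and $n\ge1$. Let $\Sigma$ be the set of subset sums of $k_1,\dots,k_m$. Then $E(k;q)=qK(\Sigma;q)$, where for a finite set $V\subset\mathbb R$
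$$K(V;q)=\Big\{\sum_{n\ge0}a_nq^n:\ a_n\in V\Big\}.$$

The set $E(k;q)$ is a Cantor set, a finite union of intervals, or a Cantorval [GN]. By Kakeya's theorem (see [GP, §1]), the second case occurs exactly when, with the terms in non-increasing order, all but finitely many terms are at most the sum of the later ones. If $e_{ij}$ is the least integer $e$ with $k_jq^e<k_i$, this condition reads
$$(1-q)k_i\le\sum_{j=1}^m k_jq^{e_{ij}}\qquad(i=1,\dots,m).\tag{K}$$
So the real problem is to decide whether $E(k;q)$ contains an interval. It does not if $q|\Sigma|<1$, because it then has measure zero.

### Previous results

* **Integer data.** For $k_i\in\mathbb N$ and $q=1/s$ with $s\in\mathbb N$, the paper [PVV] decides the type using a graph with $2^M$ vertices, where $M=\lfloor\sum k_i/(s-1)\rfloor+1$. An algorithm for the interior of integral self-affine sets appears in [HLR]. For the critical ratio $q=1/|\Sigma|$, see [GP, §2].
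* **A sufficient condition.** $K(V;q)$ contains an interval if $K(V';q)$ is an interval for some $V'\subset V$. This is an explicit condition [BBFS].
* **Typical parameters.** $K(V;q)$ has positive measure for almost every $q>1/|V|$ (see [So, BBFS] for parts of this range and [SS] in general). By Steinhaus' theorem it contains an interval for almost every $q>|V|^{-1/2}$. For typical digits the known condition is again $q^2|V|>1$ [FF].
* **Densities.** Outside a zero-dimensional set of parameters, Bernoulli convolutions have densities in every $L^p$, $p<\infty$, for $q>1/2$, and continuous densities for $q>1/\sqrt2$ [Sh, Theorem 1.3]. See [KK] for recent explicit examples.

Intervals at the sharp threshold were known for randomly perturbed sets [DSSS] and for sums of generic nonlinear Cantor sets [MY]. The two sufficient conditions above say nothing about $E(3,2;q)$ for $q\in(1/4,2/7)$. They also say nothing about the question of Keane, Smorodinsky and Solomyak [KSS] on intervals in $K(\{0,1,3\};q)$ for $q\in(1/3,2/5)$.

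### New results

Call $(k;q)$ *regular* if the following equivalence holds: $E(k;q)$ contains an interval if and only if $q|\Sigma|>1$. For a regular pair,
$$E(k;q)\text{ is a Cantorval}\iff q|\Sigma|>1\ \text{ and (K) fails}.$$

**Theorem A.**

(a) *For every $k\in(0,\infty)^m$, the pair $(k;q)$ is regular for all $q$ outside a relatively closed null subset of $(0,1)$.*

(b) *For every $q\ne2^{-m}$, the pair $(k;q)$ is regular for all $k$ outside a relatively closed null subset of $(0,\infty)^m$.*

(c) *For every integer $s\ge2$ with $s\neq 2^m$, the proportion of $k\in\{1,\dots,n\}^m$ for which $(k;1/s)$ is regular tends to 1 as $n\to\infty$.*

Parts (a) and (b) remove both integrality assumptions of [PVV]. Part (c) replaces the graph by explicit inequalities for a density-one set of the non-critical series treated there.

For example, [PVV] shows that $E(1,4,16;1/5)$ is a Cantorval. Here $|\Sigma|=8$, and for $1/8<q<1/4$ the inequality in (K) for $k_i=16$ reads $(8q-1)(4q-1)\ge0$, which fails. So $E(1,4,16;q)$ is a Cantorval on an open set of full measure in $(1/8,1/4)$. The same holds for $E(3,2;q)$ in $(1/4,2/7)$.

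An exceptional set is unavoidable, since $E(3,2;q_n)$ is null along a sequence $q_n\downarrow1/4$ [BBFS]. We do not identify the exceptions. For one prescribed integer series, the criterion of [PVV] remains the way to decide.

Theorem A follows from a general result. Let $\mathcal A$ be a finite alphabet with at least two letters, and let $U$ be an open interval. Let $q:U\to(0,1)$ and $v_a:U\to\mathbb R$ ($a\in\mathcal A$) be real-analytic. For a finite or infinite word $u$ put
$$\pi_u(t)=\sum_{j\ge1}v_{u_j}(t)q(t)^{j-1},\qquad\text{and}\qquad S_{u,t}(y)=\pi_u(t)+q(t)^ny\quad\text{if }u\in\mathcal A^n.$$
The family is *non-degenerate* if distinct infinite words give distinct functions $\pi_u$. Let $(p_a)$ be a positive probability vector. Let $\mu_t$ be the law of $\pi_u(t)$ when the letters of the infinite word $u$ are independent with law $p$.

**Theorem B.** *In a non-degenerate family, the following hold for almost every $t$ with $q(t)>\max_ap_a$.*

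(i) *The measure $\mu_t$ has a Hölder continuous density.*

(ii) *There are $n\geq1$ and a compact interval $H$ of positive length such that*
$$H\subset\bigcup_{u\in\mathcal A^n}S_{u,t}(\operatorname{int}H).\tag{1}$$

Iterating (1) shows that $H$ lies in the self-similar set. By compactness, (1) persists under all small changes of the ratio and the digits. The threshold in (i) is sharp, since no bounded density exists when $q<\max p_a$.

**Corollary C.**

1. *For every finite $V$ with $|V|\ge2$, the set $K(V;q)$ contains an interval for all $q$ in an open subset of $(1/|V|,1)$ of full measure. This includes $V=\{0,1,3\}$.*
2. *If $1/m<q<1/2$, then $K(\{v_1,\dots,v_m\};q)$ contains an interval for all $v$ in an open subset of $\mathbb R^m$ of full measure.*
3. *For almost every $q\in(1/2,1)$, the law of $\sum\pm q^n$, with independent fair signs, has a Hölder continuous density.*

### Method and external input

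We bound the area of the set of pairs $(t,x)$ at which successive approximations to the density differ noticeably. The key step, Lemma 5, shows that this area is *squared* when the word length is multiplied by a factor *smaller than 2*. After boundedly many steps the area is less than that of one square at the relevant scale, so the set is empty.

The squaring resembles the Erdős–Rényi argument for random subset sums [ER]. Lemma 4 follows the transversality method of [So, PS]. Condition (1) is a recurrent compact set in the spirit of [MY].

We use one deep theorem. A system of maps $y\mapsto v_a+qy$ is *exponentially separated* if there is $\delta>0$ such that $|\pi_u-\pi_w|\ge\delta^n$ for all large $n$ and all distinct $u,w\in\mathcal A^n$.

**Shmerkin's theorem** [Sh, Theorem 1.11 and Lemma 1.7]. *If the system is exponentially separated and $\max p_a\le q$, then for every $\varepsilon>0$ its self-similar measure satisfies $\mu([x-r,x+r])\le C_\varepsilon r^{1-\varepsilon}$ for all $x$ and all $0<r\le1$.*

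## 2. Sublevel estimates

It suffices to prove Theorem B on a compact interval $I_0\subset U$ on which $q>\max p_a$. Primes denote derivatives in $t$, and $|\cdot|$ also denotes Lebesgue measure. The *weight* of a word is $p_u=\prod_j p_{u_j}$, and that of a pair $(u,w)$ is $p_up_w$. The weight of a set of words or pairs is the sum of their weights.

**Lemma 1.** *Let $\mathcal F$ be a compact family of holomorphic functions on a connected complex neighbourhood of $I_0$, with $0\notin\mathcal F$. There are $C,\alpha>0$ such that, for all $g\in\mathcal F$, all intervals $J\subset I_0$ and all $\delta>0$,*
$$|\{t\in J:\ |g(t)|\le\delta\sup_J|g|\}|\le C\delta^\alpha|J|.$$

*Proof.* Given $g_0\in\mathcal F$, surround $I_0$ by a contour avoiding the zeros of $g_0$. For $g$ near $g_0$, let $P$ be the monic polynomial whose zeros are those of $g$ inside the contour. By Rouché's theorem and the maximum principle, $\deg P$ is constant, and $|g/P|$ is uniformly bounded above and below on $I_0$. By compactness it is enough to treat polynomials of degree at most some $d\ge1$.

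If $t\in J$ is at distance more than $\eta|J|$ from all zeros of $P$, then $\sup_J|P|\le(1+1/\eta)^d|P(t)|$. The other points of $J$ have measure at most $2d\eta|J|$. Take $\eta$ to be a large constant times $\delta^{1/d}$. ∎

Let $\mathcal D$ be the family of functions $\pi_u-\pi_w$, where $u,w$ are infinite words with $u_1\ne w_1$. It is compact on a small complex neighbourhood of $I_0$, and $0\notin\mathcal D$ by non-degeneracy. Hence $m(I):=\inf_{g\in\mathcal D}\sup_I|g|>0$ for every interval $I\subset I_0$ of positive length. Lemma 1 gives
$$|\{t\in I_0:|g(t)|\le r\}|\le Cr^\alpha\qquad(g\in\mathcal D,\ r>0).\tag{2}$$

For distinct $u,w\in\mathcal A^n$ we have $\pi_u-\pi_w=q^jg$ with $j<n$ and $g\in\mathcal D$. Apply (2) with $r=\delta^n$, where $|\mathcal A|^2\delta^\alpha<1$. By Borel–Cantelli, *almost every $t\in I_0$ is exponentially separated*. This is a weak form of a result of Hochman [Ho].

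**Lemma 2.** *There is $\beta\in(0,1]$ such that, for every compact interval $I\subset I_0$ of positive length and all $g\in\mathcal D$, $r>0$, $M\ge1$,*
$$|\{t\in I:|g|\le r,\ |g'|\le Mr\}|\le C_IMr^\beta\,|\{t\in I:|g|\le2r\}|.$$

*Proof.* The functions $g\in\mathcal D$ with $\min_{I_0}|g|\le m(I_0)/2$ form a compact family containing no constant. So Lemma 1 applies to their derivatives. Choose $\alpha\le1$ valid for these derivatives and for (2).

We may assume $2r<m(I)$, since otherwise the claim holds with a large $C_I$. Let $J$ be a component of $\{t\in I:|g|<2r\}$ containing a point where $|g|\le r$. Then $g$ belongs to the family above. Also $|g|=2r$ at an endpoint of $J$, so $\sup_J|g'|\ge r/|J|$. By Lemma 1 and (2),
$$|\{t\in J:|g'|\le Mr\}|\le C(M|J|)^\alpha|J|\le CMr^{\alpha^2}|J|.$$
Sum over $J$ and take $\beta=\alpha^2$. ∎

## 3. Non-concentration of values and derivatives

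For $u\in\mathcal A^n$ define an affine map of the plane by
$$\widehat S_{u,t}(y,z)=\big(\pi_u+q^ny,\ \ \pi_u'+nq^{n-1}q'y+q^nz\big).$$
The chain rule gives $\widehat S_{uw,t}=\widehat S_{u,t}\circ\widehat S_{w,t}$. Choose $R\ge1$, and then $R_1>0$, so large that for all $a\in\mathcal A$ and $t\in I_0$ the sets
$$B=[-R,R],\qquad \widehat B=B\times[-R_1,R_1]$$
are mapped into themselves by $S_{a,t}$ and $\widehat S_{a,t}$ respectively. Put
$$F_n(t)=\max_{x\in\mathbb R}\sum_{u\in\mathcal A^n:\ x\in S_{u,t}B}p_u,\qquad G_n(t)=\max_{\xi\in\mathbb R^2}\sum_{u\in\mathcal A^n:\ \xi\in\widehat S_{u,t}\widehat B}p_u.$$

Both sequences are submultiplicative in $n$. Finitely many compact sets with empty intersection still have empty intersection after a small perturbation. So, for fixed $n$, we have $F_n(t)\le F_n(t_0)$ and $G_n(t)\le G_n(t_0)$ for $t$ near $t_0$. This gives the following principle.

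> **Openness.** If $F_n(t_0)\le\eta^n$ for one $n\geq 1$, then $F_j(t)\le C\eta^j$ for all $j$ and all $t$ in a neighbourhood of $t_0$. The same holds for $G$.

Let $t_0$ be exponentially separated and put $\rho=q(t_0)$. Since $F_n(t_0)\le\sup_x\mu_{t_0}([x-2R\rho^n,x+2R\rho^n])$, Shmerkin's theorem and openness show that for every $\varepsilon>0$ there is a neighbourhood of $t_0$ on which
$$\rho^{1+\varepsilon}\le q(t)\le\rho^{1-\varepsilon},\qquad F_n(t)\le C\rho^{(1-\varepsilon)n}\quad\text{for all }n.\tag{3}$$

**Proposition 3.** *For almost every $t_0\in I_0$ there are $c\in(0,1]$ and a neighbourhood of $t_0$ on which, with $\rho=q(t_0)$,*
$$G_n(t)\le C\rho^{(1+c)n}\quad\text{for all }n.\tag{4}$$

*Proof.* For $u,w\in\mathcal A^n$ write $u\sim w$ if $\widehat S_{u,t}\widehat B$ meets $\widehat S_{w,t}\widehat B$. Let $T_n(t)$ be the weight of the pairs with $u\sim w$. Let $T_n^*(t)$ be the weight of those that also have $u_1\ne w_1$.

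*Step 1: a bound for pairs.* Take an exponentially separated interior point of $I_0$, with ratio $\rho$. Take a compact interval $I$ around it on which (3) holds with $\varepsilon=\beta/10$. Put $r=2R\rho^{(1-\varepsilon)n}$.

If $u\sim w$, then $g=\pi_u-\pi_w$ satisfies $|g|\le r$ and $|g'|\le Cnr$. For fixed $t$ and $u$, the words $w$ with $|g|\le2r$ have weight at most $Crq^{-n}F_n\le C\rho^{(1-3\varepsilon)n}$. Lemma 2 therefore gives
$$\int_IT_n^*\,dt\le Cn\rho^{(1+\beta-4\varepsilon)n}.$$
Hence $\sum_n\int_Iq^{-(1+\beta/4)n}T_n^*\,dt<\infty$. Countably many such intervals cover almost all of $I_0$. So $T_n^*(t)\le C_t\,q(t)^{(1+\beta/4)n}$ for almost every $t$.

Splitting pairs by their common prefix gives $T_n=\sum_{j=0}^n(\sum_ap_a^2)^jT^*_{n-j}$, with $T_0^*=1$. Moreover $\sum p_a^2\le\max p_a<q$. Thus for almost every $t$ there is $\kappa\in(0,1)$ such that
$$T_n(t)\le q(t)^{(1+\kappa)n}\quad\text{for all large }n.\tag{5}$$

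*Step 2: a bound at every point.* Fix an exponentially separated $t_0$ satisfying (5), and put $\rho=q(t_0)$. Decrease $\kappa$ so that $\max p_a\le\rho^{1+3\kappa}$. For $u\in\mathcal A^n$ define
$$d_u=\rho^{(1+\kappa)n}+\sum_{w\sim u}p_w,\qquad W=\sum_up_ud_u,\qquad\tilde p_u=\frac{p_ud_u}W.$$
If $w\sim u$, then $S_wB$ contains an endpoint of $S_uB$. So $\sum_{w\sim u}p_w\le2F_n$. By (3) and (5), we can fix $n$ so large that
$$d_u\le\rho^{(1-\kappa)n},\qquad\rho^{(1+\kappa)n}\le W\le\rho^{(1+\kappa/2)n}.$$
Then $\tilde p_u\le\rho^n$. Hence Shmerkin's theorem applies to the system $(S_u)_{u\in\mathcal A^n}$ with the weights $\tilde p$.

Fix $\xi\in\mathbb R^2$. Let $\mathcal W$ be the set of sequences $(u^1,\dots,u^j)\in(\mathcal A^n)^j$ with $\xi\in\widehat S_{u^1\cdots u^j}\widehat B$. Their intervals $S_{u^1\cdots u^j}B$ have a common point, so Shmerkin's theorem gives
$$\sum_{\mathcal W}\prod_ip_{u^i}d_{u^i}=W^j\sum_{\mathcal W}\prod_i\tilde p_{u^i}\le CW^j\rho^{(1-\kappa/4)nj}\le C\rho^{(2+\kappa/4)nj}.$$

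Among the members of $\mathcal W$ with given $u^1,\dots,u^{i-1}$, any two possible values of $u^i$ are related by $\sim$. So the sum of $p_u/d_u$ over these values is at most 1. By induction on $i$,
$$\sum_{\mathcal W}\prod_i\frac{p_{u^i}}{d_{u^i}}\le1.$$
Cauchy–Schwarz now gives $G_{nj}(t_0)\le C\rho^{(1+\kappa/8)nj}$. Taking $j$ large and using openness proves (4) with $c=\kappa/9$. ∎

## 4. Local estimates

Fix an exponentially separated interior point $t_0$ of $I_0$ satisfying Proposition 3. Keep its constant $c$, and put $\rho=q(t_0)$. We shall prove Theorem B for almost every $t$ in a neighbourhood of $t_0$. This suffices, because countably many such neighbourhoods cover almost all of $I_0$.

**Constants.** Put $\sigma=c/6$ and $b=2+2/c$. Choose an integer $M\ge2$ with $M/(M-1)\le1+\sigma$, and put $\lambda=2-1/M$. Since $\lambda<2$, we can choose an integer $\nu\geq1$ with $2^\nu\sigma\ge6\lambda^\nu$. Put
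$$\gamma=\frac{\sigma\lambda^{-\nu}}{2(b+4)}.$$
These constants depend only on $c$. For a small $\varepsilon>0$, let $I\subset I_0$ be a compact interval around $t_0$ on which (3) and (4) hold.

**Notation.** Let $N$ be a large integer and put $\theta=\rho^{\gamma N}$. In the estimates below all word lengths are at most $N$. We write
$$X\lessapprox Y\quad\text{if}\quad X\le C\rho^{-A\varepsilon N}Y.$$
Here $A$ depends only on $c$. The constant $C$ may depend on the family, on $I$ and $\varepsilon$, and on the test function $\psi$ below. It does not depend on $N$ or on the points, words and sets considered.

Only finitely many values of $A$ occur. We choose $\varepsilon$ so that $A\varepsilon\le\gamma/2$ for all of them. Thus **any quantity that is $\lessapprox\theta$ is $O(\rho^{\gamma N/2})$**. Note also that $N\lessapprox1$ and $q(t)^{\pm n}\lessapprox\rho^{\pm n}$.

For $u,w\in\mathcal A^n$ put
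$$Y_u(t,x)=q^{-n}(x-\pi_u),\qquad D_{u,w}(t)=q^{-n}(\pi_u-\pi_w)=Y_w-Y_u.$$
Let $L=2R+2$. For $t\in I$ and $|x|\le L$, differentiation gives
$$|D_{u,w}'|,\quad|D_{u,w}''|,\quad|\nabla Y_u|\ \lessapprox\ \rho^{-n}.\tag{6}$$
By (3), for all $t\in I$ and $x\in\mathbb R$,
$$\sum_{w:\ |Y_w(t,x)|\le L}p_w\lessapprox\rho^n.\tag{7}$$
Taking $x=\pi_u$, this also bounds the weight of the $w$ with $|D_{u,w}|\le L$.

Next we claim that for all $t\in I$, all $u\in\mathcal A^n$ and $\rho^n\le\tau\le1$,
$$\sum_{w:\ |D_{u,w}|\le L,\ |D_{u,w}'|\le\tau\rho^{-n}}p_w\lessapprox\tau^c\rho^n.\tag{8}$$
Choose $j\le n$ with $\rho^{j+1}<\tau\le\rho^j$. Let $\bar w$ be the prefix of length $j$ of a word $w$ in the sum. The point $(\pi_{\bar w},\pi_{\bar w}')$ is at distance $\lessapprox\rho^j$ from $(\pi_w,\pi_w')$, and hence from $(\pi_u,\pi_u')$. The set $\widehat S_{\bar w}\widehat B$ contains a disc of radius $\gtrapprox\rho^j$ centred at $(\pi_{\bar w},\pi_{\bar w}')$. So the possible prefixes have weight $\lessapprox G_j\lessapprox\rho^{(1+c)j}$. For each prefix, the possible continuations have weight $\lessapprox\rho^{n-j}$ by (7). This proves (8).

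**Lemma 4.** *Let $\Phi\in C^1(I\times\mathbb R)$ vanish for $|y|\ge L$. Suppose $|\Phi|\le1$, $|\partial_t\Phi|\le1$ and $\int\Phi(t,y)\,dy=0$ for all $t$. Then*
$$\Big|\sum_{u,w\in\mathcal A^n}p_up_w\int_I\Phi(t,D_{u,w}(t))\,dt\Big|\lessapprox\rho^{(1+\sigma)n}.$$

*Proof.* The function $\Psi(t,y)=\int_{-\infty}^y\Phi(t,z)\,dz$ vanishes for $|y|\ge L$, and $|\Psi|,|\partial_t\Psi|\le2L$. Put $D=D_{u,w}$, $\Lambda=\rho^{-2n/3}$ and $h=D'/(D'^2+\Lambda^2)$. Then $|h|\le1/\Lambda$ and $|h'|\le|D''|/\Lambda^2\lessapprox\rho^{n/3}$. We have the identity
$$\Phi(t,D)=\frac{\Lambda^2}{D'^2+\Lambda^2}\Phi(t,D)+\frac d{dt}\big[h\Psi(t,D)\big]-h'\Psi(t,D)-h\,(\partial_t\Psi)(t,D).$$
Integrate over $I$ and sum with weights. The second term leaves only boundary values. By (7), the last three terms contribute $\lessapprox\rho^{n+n/3}$.

In the first term, the pairs with $|D'|>\rho^{-5n/6}$ also contribute $\lessapprox\rho^{n+n/3}$. The other pairs contribute $\lessapprox\rho^{n+cn/6}$, by (8) with $\tau=\rho^{n/6}$. ∎

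We need two consequences.

**Close pairs.** Let $Q_{n,\delta}(t)$ be the weight of the pairs in $\mathcal A^n\times\mathcal A^n$ with $|D_{u,w}(t)|\le\delta$. Take a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Lemma 4 with $\Phi(y)=\chi(y/\delta)-\delta\chi(y)$, together with (7), gives
$$\int_IQ_{n,\delta}\,dt\lessapprox\delta\rho^n\qquad(\rho^{\sigma n}\le\delta\le1).\tag{9}$$

**Mean-square decay.** Define the operator
$$\mathcal L_t\varphi(x)=q^{-1}\sum_ap_a\,\varphi(Y_a(t,x)).$$
Fix $\psi\in C^1(I\times\mathbb R)$ that vanishes for $y\notin B$ and has $\int\psi(t,y)\,dy=0$ for all $t$. Put
$$f_n(t,x)=\big(\mathcal L_t^n\psi(t,\cdot)\big)(x)=q^{-n}\sum_{u\in\mathcal A^n}p_u\,\psi(t,Y_u(t,x)).$$
This function is supported in $I\times B$. By (6) and (7),
$$|f_n|\lessapprox1,\qquad|\nabla f_n|\lessapprox\rho^{-n}.\tag{10}$$
With $\Phi(t,y)=\int\psi(t,z)\psi(t,z+y)\,dz$, we have $q^n\int f_n^2\,dx=\sum_{u,w} p_up_w\Phi(t,D_{u,w})$. A constant multiple of $\Phi$ satisfies the hypotheses of Lemma 4. Therefore
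$$\int_I\int_{\mathbb R}f_n^2\,dx\,dt\lessapprox\rho^{\sigma n}.\tag{11}$$

## 5. The squaring lemma

For $Z\subset I\times B$, let $\operatorname{ar}_\ell(Z)$ be $\rho^{2\ell}$ times the least number of axis-parallel squares of side $\rho^\ell$ needed to cover $Z$. A nonempty set has $\operatorname{ar}_\ell(Z)\ge\rho^{2\ell}$. Distances in the plane are taken in the maximum norm.

**Lemma 5.** *Let $N$ be sufficiently large. Suppose that $n\le\ell\le(1+\sigma)n$, $\ \ell+n\le N$ and $\theta^{2/c}\ge\rho^{n/2}$. For every $Z\subset I\times B$ there is $X\subset I$ with $|X|\le2\rho^{\varepsilon N}$ such that the set*
$$Z^+=\Big\{(t,x)\in(I\setminus X)\times\mathbb R:\ \sum_{u\in\mathcal A^n:\ (t,Y_u(t,x))\in Z}p_u\ge\theta\rho^n\Big\}$$
*is contained in $I\times B$ and satisfies*
$$\operatorname{ar}_{\ell+n}(Z^+)\lessapprox\theta^{-b}\operatorname{ar}_\ell(Z)^2.$$

*Proof.* The inclusion follows from $S_{u,t}B\subset B$. Put $r=\rho^\ell$, $\delta=\rho^{\ell-n}$ and $\tau=\theta^{2/c}$. Then $\rho^{n/2}\le\tau\le\theta$ and $\rho^{\sigma n}\le\delta\le1$.

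*Step 1: discarding parameters.* Partition $I$ into intervals $J$ with lengths between $r/2$ and $r$. Let $Z_J\subset[-R-1,R+1]$ be the open $r$-neighbourhood of
$$\{y:(t,y)\in Z\text{ for some }t\in J\}.$$
Then $\sum_J|J||Z_J|\le C\operatorname{ar}_\ell(Z)$. Apply Markov's inequality to this sum and to (9). After we discard intervals of total length at most $2\rho^{\varepsilon N}$, every remaining $J$ satisfies
$$|Z_J|\lessapprox\operatorname{ar}_\ell(Z),\qquad Q_{n,\delta}(t_J)\lessapprox\delta\rho^n=r\quad\text{for some }t_J\in J.\tag{12}$$
Let $X$ be the union of the discarded intervals. For each remaining $J$ put
$$V_J=\Big\{(t,x)\in J\times\mathbb R:\ \sum_{u\in\mathcal A^n:\ Y_u(t,x)\in Z_J}p_u\ge\theta\rho^n\Big\}.$$

*Step 2: keeping transversal pairs.* Call a pair $(u,w)$ *transversal at $t$* if $|D_{u,w}'(t)|>\tau\rho^{-n}$. Let $J_{u,w}$ be the set of such $t\in J$.

Take $(t,x)\in V_J$ and a word $u$ with $Y_u\in Z_J$. Every $w$ with $Y_w\in Z_J$ has $|D_{u,w}|\le L$. By (8), those $w$ for which $(u,w)$ is not transversal have weight $\lessapprox\theta^2\rho^n$. For large $N$ this is at most $\theta\rho^n/2$. So the transversal pairs with $Y_u,Y_w\in Z_J$ have weight at least $\theta^2\rho^{2n}/2$.

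Put $\phi(y)=|Z_J\cap(Z_J-y)|$, so that $\int\phi=|Z_J|^2$. Integrating first in $x$ and then in $t$ gives
$$\tfrac12\theta^2\rho^{2n}|V_J|\le\sum_{u,w}p_up_w\int_{J_{u,w}}q(t)^n\phi(D_{u,w}(t))\,dt.\tag{13}$$

*Step 3: changing variables.* By (6), the oscillation of $D_{u,w}'$ on $J$ is $\lessapprox\rho^{-n}r\le1$. On the other hand, $\tau\rho^{-n}\ge\rho^{-n/2}\ge1/\theta$. So if $J_{u,w}\ne\emptyset$ and $N$ is large, $D_{u,w}$ is strictly monotone on $J$. Hence
$$\int_{J_{u,w}}\phi(D_{u,w}(t))\,dt\le\tau^{-1}\rho^n\int_{D_{u,w}(J)}\phi(y)\,dy.\tag{14}$$

We claim that for every $y$,
$$\sum_{u,w:\ y\in D_{u,w}(J)}p_up_w\lessapprox r.\tag{15}$$
By (6), each pair in this sum has $|D_{u,w}(t_J)-y|\lessapprox\delta$. Let $\omega_i$ be the weight of the words $u$ with $q(t_J)^{-n}\pi_u(t_J)\in[i\delta,(i+1)\delta)$. The sum in (15) is bounded by $\lessapprox1$ sums of the form $\sum_i\omega_i\omega_{i+j}$. By Cauchy–Schwarz, each of these is at most $\sum_i\omega_i^2\le Q_{n,\delta}(t_J)$. So (15) follows from (12).

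Combining (12)–(15) gives
$$|V_J|\lessapprox\theta^{-2}\tau^{-1}r|Z_J|^2\lessapprox\theta^{-b}\,|J|\operatorname{ar}_\ell(Z)^2.$$
Therefore $V^*=\bigcup_JV_J$ has area $\lessapprox\theta^{-b}\operatorname{ar}_\ell(Z)^2$.

*Step 4: from area to covering number.* By (6) there is $r_1\le r\rho^n/2$, with $r_1\gtrapprox r\rho^n$, such that moving a point of $I\times B$ by at most $r_1$ within $I\times\mathbb R$ changes every $Y_u$ by less than $r$.

Suppose $(t,x)\in Z^+$ and $t\in J$. Then every point of $J\times\mathbb R$ within distance $r_1$ of $(t,x)$ lies in $V_J$. So $V^*$ has area at least $r_1^2$ in the $r_1$-ball about each point of $Z^+$. A maximal $2r_1$-separated subset of $Z^+$ thus has at most $|V^*|/r_1^2$ points. It follows that $\operatorname{ar}_{\ell+n}(Z^+)\lessapprox|V^*|$. ∎

## 6. Proof of Theorem B

**Proposition 6.** *For every $\psi$ as in Section 4 and almost every $t\in I$, there is $C_t$ such that $\sup_x|f_n(t,x)|\le C_t\,\rho^{\gamma n/2}$ for all $n$.*

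*Proof.* Let $N$ be a large multiple of $(2M-1)^\nu$. Define the integers
$$\ell_j=\lambda^{j-\nu}N\quad(0\le j\le\nu),\qquad n_j=\ell_{j+1}-\ell_j=(1-1/M)\ell_j\quad(0\le j<\nu).$$
Then $n_j\le\ell_j\le(1+\sigma)n_j$. By the choice of $\gamma$, we have $\theta^{b+4}=\rho^{\sigma\ell_0/2}$. In particular $\theta^{2/c}\ge\rho^{\sigma\ell_0/2}\ge\rho^{n_j/2}$. So Lemma 5 applies to each pair $(\ell_j,n_j)$.

Let $Z_0=\{(t,x)\in I\times B:|f_{\ell_0}(t,x)|>\theta\}$. By (10), $|f_{\ell_0}|>\theta/2$ within a distance $\gtrapprox\theta\rho^{\ell_0}$ of each point of $Z_0$. By (11) and the packing argument of Step 4,
$$\operatorname{ar}_{\ell_0}(Z_0)\lessapprox\theta^{-4}\rho^{\sigma\ell_0}.$$

Define $Z_{j+1}=Z_j^+$ by Lemma 5 with $(\ell,n)=(\ell_j,n_j)$, and let $X_j$ be the discarded set. The numbers $a_j=\theta^{-b}\operatorname{ar}_{\ell_j}(Z_j)$ satisfy
$$a_0\lessapprox\rho^{\sigma\ell_0/2},\qquad a_{j+1}\lessapprox a_j^2.$$
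The number of steps $\nu$ depends only on $c$, so
$$\operatorname{ar}_N(Z_\nu)\le a_\nu\lessapprox\rho^{2^\nu\sigma\ell_0/2}\le\rho^{3N}.$$
For large $N$ this forces $\operatorname{ar}_N(Z_\nu)<\rho^{2N}$. Hence **$Z_\nu$ is empty**.

Now let $t\in I\setminus\bigcup_jX_j$. We show by induction on $j$ that
$$|f_{\ell_j}(t,x)|\lessapprox\theta\quad\text{whenever }(t,x)\notin Z_j.$$
For $j=0$ this is the definition of $Z_0$. Suppose $(t,x)\notin Z_{j+1}$, and write
$$f_{\ell_{j+1}}(t,x)=q^{-n_j}\sum_{u\in\mathcal A^{n_j}}p_u\,f_{\ell_j}(t,Y_u(t,x)).$$
Only words with $Y_u\in B$ contribute. Those with $(t,Y_u)\notin Z_j$ contribute $\lessapprox\theta$, by (7) and the induction hypothesis. Those with $(t,Y_u)\in Z_j$ have weight less than $\theta\rho^{n_j}$, so by (10) they also contribute $\lessapprox\theta$. This completes the induction.

Taking $j=\nu$, we get $\sup_x|f_N(t,x)|\le C\rho^{\gamma N/2}$ outside a set of parameters of measure at most $2\nu\rho^{\varepsilon N}$. By Borel–Cantelli, for almost every $t$ this holds for all large multiples $N$ of $(2M-1)^\nu$. The bound for the remaining lengths follows from $\|\mathcal L_t\varphi\|_\infty\le q^{-1}\|\varphi\|_\infty$. ∎

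*Proof of Theorem B.* Choose a countable family of $C^1$ probability densities $\varphi$ supported in $B$, such that every open subinterval of $B$ contains the support of one of them. For each $\varphi$, apply Proposition 6 to $\psi(t,\cdot)=\mathcal L_t\varphi-\varphi$. The interval $I$ does not depend on $\psi$. So for almost every $t\in I$ and every $\varphi$ in the family,
$$\|\mathcal L_t^{n+1}\varphi-\mathcal L_t^n\varphi\|_\infty\le C_{t,\varphi}\,\rho^{\gamma n/2}.$$

The function $\mathcal L_t^n\varphi$ is the density of $\pi_u(t)+q^n\zeta$, where $u\in\mathcal A^n$ has law $(p_u)$ and $\zeta$ is independent with density $\varphi$. These laws converge weakly to $\mu_t$. Hence $\mathcal L_t^n\varphi$ converges uniformly to a continuous density $f$ of $\mu_t$, which is the same for every $\varphi$.

Since $\mathcal L_t^n\varphi$ has Lipschitz constant at most $Cq^{-2n}$,
$$|f(x)-f(y)|\le C\rho^{\gamma n/2}+Cq^{-2n}|x-y|\quad\text{for all }n.$$
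Choosing $n$ with $q^{4n}$ comparable to $|x-y|$ proves (i).

For (ii), take a compact interval $H\subset B$ of positive length on which $f>0$, and take $\varphi$ supported in $\operatorname{int}H$. For large $n$ we have $\mathcal L_t^n\varphi>0$ on $H$. Thus for every $x\in H$ there is $u\in\mathcal A^n$ with $Y_u(t,x)\in\operatorname{int}H$. This is (1). ∎

## 7. Proofs of Theorem A and Corollary C

We use uniform weights throughout.

**Varying the ratio.** Take $\mathcal A=V$, $v_a(t)=a$ and $q(t)=t$. This family is non-degenerate, because a power series determines its coefficients. The ratios for which (1) holds for some $H$ and $n$ form an open set. By Theorem B, this set has full measure in $(1/|V|,1)$. This proves Corollary C(1).

Taking $V=\Sigma$ proves Theorem A(a), since $E(k;q)$ is null for $q<1/|\Sigma|$. Taking $V=\{-1,1\}$ in Theorem B(i) proves Corollary C(3).

**Varying the coefficients.** Let $\mathcal A\subset\{0,1\}^m$ and fix $q$ with $1/|\mathcal A|<q<1/2$. Let $\mathcal O$ be the set of $k\in\mathbb R^m$ for which the system with digits $a\cdot k$ ($a\in\mathcal A$) satisfies (1) for some $H$ and $n$. It is open and invariant under positive dilations.

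Fix $k$ with nonzero coordinates and consider $v_a(t)=\sum_ia_ik_it^i$ for $t>0$. Then
$$\pi_u(t)=\sum_{i=1}^mk_it^i\sum_{j\ge1}(u_j)_i\,q^{j-1}.$$
Since $q<1/2$, the coefficients of this polynomial determine $u$. So the family is non-degenerate, and $(k_1t,\dots,k_mt^m)\in\mathcal O$ for almost every $t$.

By Fubini's theorem there is one $t>0$ for which this holds for almost every $k$. The map $k\mapsto(k_it^i)_i$ is a linear bijection, so $\mathcal O$ has full measure. Taking $\mathcal A$ to be the standard basis proves Corollary C(2).

For Theorem A(b), first discard the finitely many hyperplanes on which $|\Sigma|<2^m$. There are three cases.

* If $q<2^{-m}$, then $E(k;q)$ is null.
* If $q>2^{-m}$ and $q\ge1/2$, then $E(k;q)$ is an arithmetic sum of $m$ intervals.
* If $2^{-m}<q<1/2$, use the set $\mathcal O$ for $\mathcal A=\{0,1\}^m$.

In each case the non-regular $k$ lie in a relatively closed null set $\mathcal N\subset(0,\infty)^m$ that is invariant under positive dilations. This proves (b).

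Finally, take $q=1/s$. The closure of $\mathcal N\cap(0,1]^m$ is compact and null, so it has Jordan content zero. It therefore contains $o(n^m)$ points of $n^{-1}\mathbb Z^m$. By dilation invariance, this proves (c). ∎

## References

[BBFS] T. Banakh, A. Bartoszewicz, M. Filipczak, E. Szymonik, *Topological and measure properties of some self-similar sets*, Topol. Methods Nonlinear Anal. 46 (2015); arXiv:1403.0098.

[DSSS] M. Dekking, K. Simon, B. Székely, N. Szekeres, *The interior of randomly perturbed self-similar sets on the line*, Adv. Math. 448 (2024), 109724.

[ER] P. Erdős, A. Rényi, *Probabilistic methods in group theory*, J. Analyse Math. 14 (1965).

[FF] D.-J. Feng, Z. Feng, *Typical self-affine sets with non-empty interior*, arXiv:2209.09126.

[GN] J. A. Guthrie, J. E. Nymann, *The topological structure of the set of subsums of an infinite series*, Colloq. Math. 55 (1988); proof completed by J. E. Nymann and R. A. Sáenz, Colloq. Math. 83 (2000).

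[GP] S. Głąb, F. Prus-Wiśniowski, *Achievement sets – current results and open problems*, arXiv:2512.17285.

[HLR] X.-G. He, K.-S. Lau, H. Rao, *Self-affine sets and graph-directed systems*, Constr. Approx. 19 (2003).

[Ho] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).

[KK] S. Kittle, C. Kogler, *On $L^p$ density of self-similar measures and Bernoulli convolutions*, arXiv:2611.17277.

[KSS] M. Keane, M. Smorodinsky, B. Solomyak, *On the morphology of γ-expansions with deleted digits*, Trans. Amer. Math. Soc. 347 (1995).

[MY] C. G. Moreira, J.-C. Yoccoz, *Stable intersections of regular Cantor sets with large Hausdorff dimensions*, Ann. of Math. 154 (2001).

[PS] Y. Peres, W. Schlag, *Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions*, Duke Math. J. 102 (2000).

[PVV] M. Pratsiovytyi, Ya. Vynnyshyn, O. Vynnyshyn, *A criterion for the set of subsums to be a Cantorval for a certain class of multigeometric series*, arXiv:2611.12214.

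[Sh] P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019); arXiv:1609.07802.

[So] B. Solomyak, *On the random series $\sum\pm\lambda^n$ (an Erdős problem)*, Ann. of Math. 142 (1995).

[SS] P. Shmerkin, B. Solomyak, *Absolute continuity of self-similar measures, their projections and convolutions*, Trans. Amer. Math. Soc. 368 (2016).
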